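# The exact dimension of the varieties of Lie, associative and commutative algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $n$ and in every characteristic, we determine the dimension, the largest irreducible components and the number of parameters of the varieties of $n$-dimensional Lie, associative and commutative algebras. This replaces Neretin's 1987 estimates by exact formulas, and confirms for large $n$ a formula proposed by Poonen. We also count these algebras over $\mathbb F_q$ up to isomorphism, with relative error $O(q^{-cn^2})$. Almost all isomorphism classes of Lie algebras are nilpotent, but almost no Lie brackets are.

## 1. Introduction

Let $k$ be an algebraically closed field. The structure constants of $n$-dimensional associative, commutative associative, and Lie algebras form affine varieties $\mathrm{Ass}_n$, $\mathrm{Com}_n$, $\mathrm{Lie}_n$, defined over $\mathbb Z$. No unit is required, and Lie brackets are alternating. We write $\mathrm{Ass}^1_n$ and $\mathrm{Com}^1_n$ for the varieties of pairs (multiplication, unit).

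We ask for the dimension of each such variety $X$, and for its *number of parameters* $\max_j(\dim X_{(j)}-j)$. Here $X_{(j)}$ is the union of the $j$-dimensional $\mathrm{GL}_n$-orbits.

### Previous results

- Neretin [N] adapted the enumeration of $p$-groups by Higman [H] and Sims [S]. Over $\mathbb C$ he obtained $\frac2{27}n^3+O(n^{8/3})$ for Lie and commutative algebras, and $\frac4{27}n^3+O(n^{8/3})$ for associative algebras. At this precision the two questions coincide.
- Poonen [P] proved $\dim\mathrm{Com}^1_n=\frac2{27}n^3+O(n^{8/3})$ in every characteristic. He gave an explicit lower bound and suggested that it is exact for $n\ge 11$ [P, Theorem 9.2 and Remark 9.5].
- Blackburn and McLean [BM] obtained the error term $O(n^{5/2})$ in the related count of rings of order $p^n$.
- In 2026, Su and Xia [SX] and Li and Qiao [LQ] proved that almost all $p$-groups have class two. Li and Qiao also announced analogues for finite rings, with $p$ fixed and proofs to appear. Their announced bounds would give the non-unital associative case of Theorem B below over a fixed prime field. Counts over a fixed field do not determine dimensions.

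To my knowledge, even the coefficient of $n^2$ in the dimension was unknown for all five varieties.

### New results

Put $b(r)=r^2,\ \binom{r+1}2,\ \binom r2$ in types Ass, Com, Lie respectively.

**Theorem A.** *There is an absolute constant $n_0$ such that the following hold for all $n\ge n_0$ and all $k$.*

1. *The dimension $D(n)$ of the variety is as follows.*

| Variety | $D(n)$ | where $r$ is |
|---|---|---|
| $\mathrm{Ass}_n$ | $r(r+1)(n-r)$ | $\lfloor (2n+1)/3\rfloor$ |
| $\mathrm{Com}_n$ | $\frac12r(r+3)(n-r)$ | $\lfloor 2n/3\rfloor$ |
| $\mathrm{Lie}_n$ | $\frac12r(r+1)(n-r)+r$ | $\lfloor (2n+1)/3\rfloor$ |

2. *Exactly one component has dimension $D(n)$, except that $\mathrm{Ass}_n$ has a second one, with $r-1$ in place of $r$, when $n\equiv1\pmod 3$. In types Ass and Com, the general member $E$ has $E^3=0$ and $\dim E/E^2=r$. In type Lie it is $kx_0\ltimes(V_0\oplus Z)$. Here $V_0\oplus Z$ is two-step nilpotent with derived algebra $Z$ of dimension $n-r$, and $x_0$ acts as $1$ on $V_0$ and as $2$ on $Z$.*

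3. *The varieties $\mathrm{Ass}^1_n$ and $\mathrm{Com}^1_n$ have dimension $D(n-1)+2n-1$. Their largest components arise by adjoining a unit to those in dimension $n-1$.*

4. *The number of parameters is*
$$M(n)=1+\max_{r+z=n}\bigl(b(r)z-r^2-z^2\bigr),$$
*or $M(n-1)$ in the unital cases.*

For $\mathrm{Com}^1_n$, part 3 is the value proposed by Poonen. I do not compute $n_0$, so his suggestion is not settled here for $11\le n<n_0$.

**Corollary.** *Let $n\ge n_0$, $r=\lfloor(2n-2)/3\rfloor$ and $d\ge r$. Then*
$$\dim\mathrm{Hilb}_n(\mathbb A^d_k)=\tfrac12r(r+3)(n-1-r)+nd-(n-1)^2 .$$
*Exactly one component has this dimension. Its general point is a local scheme with Hilbert function $(1,r,n-1-r)$.*

**Theorem B.** *There is an absolute $c>0$ such that, uniformly in the prime power $q$, the number of isomorphism classes of $n$-dimensional $\mathbb F_q$-algebras of type Ass, Com or Lie is*
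$$\bigl(1+O(q^{-cn^2})\bigr)\sum_{r+z=n}\omega(r,z),\qquad \omega(r,z)=\frac{(q-1)\,q^{b(r)z}}{|\mathrm{GL}_r(\mathbb F_q)|\,|\mathrm{GL}_z(\mathbb F_q)|},$$
*for $n\ge n_0$. For unital algebras the same formula holds with $r+z=n-1$.*

**Theorem C.** *Let $n\ge n_0$. All but a proportion $q^{-cn^2}$ of the isomorphism classes of $n$-dimensional Lie algebras over $\mathbb F_q$ are two-step nilpotent. All but a proportion $q^{-n/2}$ of the Lie brackets on $\mathbb F_q^n$ are solvable and not nilpotent.*

### Method

The starting point is the unified product of Agore and Militaru [AM]. They describe an algebra $A\oplus V$ with subalgebra $A$ by four actions between $A$ and $V$, a product $V\times V\to V$, and a cocycle $V\times V\to A$. Once the other five maps are fixed, their axioms are affine-linear in the cocycle.

We show that $A$ can always be chosen so that those five maps are described by only $O(n^{11/4})$ field elements (§2). The cubic term of the count is then the dimension of a kernel. A nearly maximal kernel forces the algebra to be close to a standard form (§§3–4). An algebra that is close to standard, but not standard, loses at least $cn^2$ parameters (§§5–7). No structure theory is used, which is why Lie algebras in small characteristic are covered.

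The families giving the lower bounds are classical constructions, and the new content is the upper bounds. Two devices come from Sims [S]: cutting a basis into blocks (§2), and choosing few elements whose products span a given space (§5).

### Conventions

"Algebra" means an algebra of one fixed type, Ass, Com or Lie. All products, including brackets, are written $xy$. According to the type, $\mathrm{Bil}(V,Z)$ denotes all, symmetric, or alternating bilinear maps $V\times V\to Z$. It has dimension $b(\dim V)\dim Z$.

Until §8, $F=\mathbb F_q$, $E=F^n$, and $n$ is large. Implied constants are absolute, and $c$ is a positive absolute constant that may decrease from line to line.

Put $\gamma=4/27$ in type Ass and $\gamma=2/27$ otherwise. Then
$$b(r)(n-r)=\tfrac{27}{4}\gamma\, r^2(n-r)+O(n^2).\tag{1}$$
On $[0,n]$, the main term has its unique maximum $\gamma n^3$ at $r=2n/3$.

## 2. Linearising over a subalgebra

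Let $\mu$ be an algebra structure on $E$ and $A$ a subalgebra. Regard $\mathrm{Bil}(E/A,A)$ as a subspace of $\mathrm{Bil}(E,E)$. For $\delta$ in this subspace put
$$\partial\delta(x,y,u)=\begin{cases}x\,\delta(y,u)-\delta(xy,u)+\delta(x,yu)-\delta(x,y)\,u&\text{(Ass, Com)},\\ \sum_{\rm cyc}\bigl(x\,\delta(y,u)+\delta(x,yu)\bigr)&\text{(Lie)}.\end{cases}$$
Let $C(\mu,A)$ be the kernel of $\partial$ on $\mathrm{Bil}(E/A,A)$.

The map $\delta$ takes values in $A$ and vanishes when an argument lies in $A$. So the associativity or Jacobi identity for $\mu+\delta$ has no term quadratic in $\delta$. Hence $\mu+\delta$ is an algebra if and only if $\delta\in C(\mu,A)$.

**Proposition 1.** *Let $\eta>0$. All but $q^{(\gamma-\eta)n^3+O(n^{11/4})}$ algebras $\mu$ on $E$ have a subalgebra $A$ with $\dim C(\mu,A)>(\gamma-\eta)n^3$.*

*Proof.* Cut the standard basis into at most $\lceil\sqrt n\rceil$ blocks of size at most $\lceil\sqrt n\rceil$. Start with $A=0$. If $A$ and two blocks, possibly equal, generate a subalgebra of dimension greater than $\dim A+n^{3/4}$, replace $A$ by that subalgebra and repeat. This stops within $n^{1/4}$ steps, so the final $A$ is generated by $O(n^{3/4})$ basis vectors.

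Record these generators and their left and right multiplication operators on $E$. There are $q^{O(n^{11/4})}$ possibilities. The record determines $A$ and all products with a factor in $A$, since $L_{aa'}=L_aL_{a'}$ and $R_{aa'}=R_{a'}R_a$, or $L_{aa'}=[L_a,L_{a'}]$ in type Lie.

For each of the $O(n)$ pairs of blocks, the products of their elements span a subspace of $E/A$ of dimension at most $n^{3/4}$. Record this subspace, for which there are at most $q^{n^{7/4}}$ choices. Then record each product of two basis vectors modulo $A$, with at most $q^{n^{3/4}}$ choices each.

There are $q^{O(n^{11/4})}$ records in total. Every algebra with the same record as $\mu$ lies in $\mu+C(\mu,A)$, and the bound follows. ∎

## 3. Two lemmas of linear algebra

All spaces in this section are finite-dimensional.

**Lemma 2.** *Let $A\subseteq E$ be vector spaces, and let $L_x:A\to E$ be linear maps depending linearly on $x\in U$. Call $R\subseteq A$ displaced if no nonzero $w\in R$ has $L_xw\in R$ for all $x$. Let $m$ be the largest dimension of a displaced subspace. Then there are $\nu\in U^*$ and $W\subseteq A$ of codimension at most $3m$ such that $L_xw=\nu(x)w$ for all $x\in U$, $w\in W$.*

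*Proof.* For every subspace $B\subseteq A$, the natural map $B\to\mathrm{Hom}(U,E/B)$ has rank at most $m$, because a complement of its kernel is displaced.

Let $R$ be displaced of dimension $m$. Choose at most $m$ functionals vanishing on $R$, with common kernel $E_1$, such that $R\to\mathrm{Hom}(U,E/E_1)$ is still injective. The map $A\cap E_1\to\mathrm{Hom}(U,E/E_1)$ has rank at most $m$. Its kernel $B$ therefore satisfies $A\cap E_1=R\oplus B$, and has codimension at most $2m$ in $A$.

Let $0\ne w\in B$. Since $R+Fw$ is not displaced, it contains some $w'\neq0$ with $L_xw'\in R+Fw\subseteq E_1$ for all $x$. Then $w'\in B\cap(R+Fw)=Fw$. Hence $L_xw\in R+Fw$ for all $x$.

So $L_x$ maps $B$ into $R\oplus B$. Its $B$-component preserves every line and is therefore a scalar $\nu(x)$. Take $W$ to be the kernel of $B\to\mathrm{Hom}(U,E/B)$, which has codimension at most $m$ in $B$. ∎

**Lemma 3.** *Let $U\to V$, $x\mapsto\bar x$, be a linear surjection and $\beta:U\times U\to V$ a bilinear map. For a subspace $S\subseteq U$, let $m(S)$ be the dimension of the span of $\beta(S,S)$ in $V/\bar S$. Put $m=\max_S m(S)$.*

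(a) *For each $m'\le m$ there is $S$ with $\dim S\le2m'$ and $m(S)\ge m'$.*

(b) *There are $\alpha,\alpha'\in U^*$ and $T\subseteq V$ with $\dim T\le3m+3$ such that $\beta(x,y)\equiv\alpha(x)\bar y+\alpha'(y)\bar x\pmod T$ for all $x,y$.*

*Proof.* (a) Start with a maximising $S$. Take the span of the arguments of $m'$ values that are independent modulo $\bar S$.

(b) Choose $S$ with $m(S)=m$ and $\dim S\le2m$, and let $T$ be spanned by $\bar S$ and $\beta(S,S)$. Then $\dim T\le3m$. If $\dim V/T\le3$, replace $T$ by $V$ and we are done. So assume $\dim V/T\ge4$. Call elements of $U$ independent if their images in $V/T$ are.

Let $x,y$ be independent and put $S'=S+Fx+Fy$. Then $T\cap\bar S'=\bar S$, so $T$ already has an $m$-dimensional image in $V/\bar S'$. By maximality, $\beta(S',S')\subseteq T+\bar S'$. Thus
$$\beta(x,y)\equiv a(x,y)\,\bar y+a'(x,y)\,\bar x\pmod T$$
for unique scalars $a(x,y)$ and $a'(x,y)$.

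If $x,y,y'$ are independent, expanding $\beta(x,y+y')$ gives $a(x,y)=a(x,y')$. As $\dim V/T\ge4$, any two choices of $y$ can be compared with a third. So $a(x,y)$ depends only on $x$. Likewise $a'(x,y)$ depends only on $y$.

Take a basis $(v_i)$ of $V/T$, and a second basis consisting of $v_1+v_2+v_3$ and the $v_1+v_j$ for $j\ge2$. No member of the first is proportional to a member of the second. Choose bases $(x_i)$ and $(y_j)$ of $U$ whose images lie in the first and second basis respectively, with repetitions allowed. Every pair $x_i,y_j$ is independent.

Define $\alpha(x_i)=a(x_i,y_j)$ and $\alpha'(y_j)=a'(x_i,y_j)$. The congruence in (b) holds on all pairs $(x_i,y_j)$, hence everywhere. ∎

## 4. Algebras with many cocycles

**Proposition 4.** *For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for large $n$, uniformly in $q$. If $\dim C(\mu,A)>(\gamma-\eta)n^3$, then there are $\lambda\in E^*$ and subspaces $0\ne W\subseteq J\subseteq E$ with $\dim J/W\le\varepsilon n$ such that, for all $x,y\in E$ and $w\in W$,*
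$$\begin{aligned}&xw=wx=\lambda(x)w,&&xy\equiv\lambda(x)y+\lambda(y)x\pmod J&&\text{(Ass, Com)},\\ &xw=2\lambda(x)w,&&xy\equiv\lambda(x)y-\lambda(y)x\pmod J&&\text{(Lie)}.\end{aligned}$$

*Proof.* Consider any sequence of examples, with varying $q$, in which $n\to\infty$ and $\dim C(\mu,A)\ge(\gamma-o(1))n^3$. It suffices to find $\lambda,W,J$ with $\dim J/W=o(n)$.

Put $V=E/A$ and $v=\dim V$. By (1), we have $v=(2/3+o(1))n$, and $\partial$ has rank $o(n^3)$ on $\mathrm{Bil}(V,A)$.

*Step 1: $E$ acts by scalars on most of $A$.* Apply Lemma 2 to the left multiplications $L_x:A\to E$. Let $R$ be displaced of maximal dimension $m$. Choose $x_1,\dots,x_m\in E$ such that no nonzero $w\in R$ has all $x_iw\in R$. For $\delta\in\mathrm{Bil}(V/\langle\bar x_1,\dots,\bar x_m\rangle,R)$ we have, in every type,
$$\partial\delta(x_i,y,u)\equiv x_i\,\delta(y,u)\pmod R .$$
So $\partial$ is injective on this space, and $m\,b(v-m)=o(n^3)$. Since $m\le n-v$, we have $v-m\ge(1/3-o(1))n$. Hence $m=o(n)$.

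The same argument applies to right multiplications. We obtain $W\subseteq A$ of codimension $o(n)$ and $\nu,\nu'\in E^*$ with $xw=\nu(x)w$ and $wx=\nu'(x)w$ for $w\in W$.

*Step 2: the product modulo $A$.* For $\theta\in\mathrm{Bil}(V,F)$ and $w\in W$ we have $\partial(\theta\otimes w)=\partial'\theta\otimes w$, where
$$\partial'\theta(x,y,u)=\begin{cases}\nu(x)\theta(y,u)-\theta(xy,u)+\theta(x,yu)-\nu'(u)\theta(x,y)&\text{(Ass, Com)},\\ \sum_{\rm cyc}\bigl(\nu(x)\theta(y,u)+\theta(x,yu)\bigr)&\text{(Lie)}.\end{cases}$$
As $\dim W=(1/3+o(1))n$, the rank of $\partial'$ is $o(n^2)$.

Apply Lemma 3 to $E\to V$ and $\beta(x,y)=\overline{xy}$, with $m$ now as in that lemma. Put $m'=\min(m,\lfloor n/10\rfloor)$ and take $S$ from part (a). For $\theta\in\mathrm{Bil}(V/\bar S,F)$ and $x,y\in S$ we have, in every type,
$$\partial'\theta(x,y,u)=-\theta(xy,u).$$
Write $V/\bar S=P\oplus Q$, where $P$ is an $m'$-dimensional subspace of the span of these products $xy$. The restriction of $\theta$ to $P\times Q$ is arbitrary, and it is determined by $\partial'\theta$. So $m'(v-3m')=o(n^2)$. This gives $m'=o(n)$, and therefore $m=o(n)$.

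Part (b) now gives $J\supseteq A$ with $\dim J/A=o(n)$ and
$$xy\equiv\alpha(x)y+\alpha'(y)x\pmod J.$$
In type Lie, $xx=0$ shows that $\alpha+\alpha'$ vanishes outside the proper subspace $J$, so $\alpha'=-\alpha$.

*Step 3: the functionals agree.* For $\theta\in\mathrm{Bil}(E/J,F)$, substitution in types Ass and Com gives
$$\partial'\theta(x,y,u)=(\nu-\alpha)(x)\,\theta(y,u)+(\alpha-\alpha')(y)\,\theta(x,u)+(\alpha'-\nu')(u)\,\theta(x,y).$$
In type Lie it gives
$$\partial'\theta(x,y,u)=\textstyle\sum_{\rm cyc}(\nu-2\alpha)(x)\,\theta(y,u).$$
Suppose one of the functionals in parentheses is nonzero at some $x_0$. Putting $x_0$ in the corresponding slot shows that $\partial'$ is injective on $\mathrm{Bil}(E/(J+Fx_0),F)$. This space has dimension at least $cn^2$, a contradiction. So all these functionals vanish, and $\lambda=\alpha$ works. ∎

## 5. The defect

A *weight* for an algebra is any $\lambda\in E^*$ in type Lie. In types Ass and Com the only weight is $\lambda=0$. Given a weight, put
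$$x*y=xy-\lambda(x)y+\lambda(y)x,\qquad x\circ w=xw-2\lambda(x)w .$$
For any alternating product and any $\lambda$,
$$\textstyle\sum_{\rm cyc}x\circ(y*u)=\sum_{\rm cyc}x(yu).\tag{2}$$
Indeed, the terms linear in $\lambda$ sum to $(1+1-2)\sum_{\rm cyc}\lambda(x)\,yu$, and the quadratic terms cancel.

Let $I$ be the span of all $x*y$. Let $Z$ be the set of $w\in I$ such that $x\circ w=0$ for all $x$ and, in types Ass and Com, also $wx=0$ for all $x$. The *defect* of the weighted algebra is $t=\dim I/Z$.

**Lemma 5.** *Fix $Z\subseteq I\subseteq E$ with $\dim I/Z=t$. The weighted algebras with these $I$ and $Z$ can be divided into $q^{O(t^2n+n)}$ groups, such that two multiplications in one group differ by an element of $\mathrm{Bil}(E/I,Z)$.*

*Proof.* Put $K=I/Z$. Choose a set $X$ of at most $3t$ standard basis vectors with the following properties.

(i) The elements $a*a'$, for $a,a'\in X$, span $K$.

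(ii) If $w\in I$ and $a\circ w=0$ for all $a\in X$ (and $wa=0$ in types Ass and Com), then $w\in Z$.

Property (i) needs at most $2t$ vectors and (ii) at most $t$.

Record $\lambda$ and $X$. For each $a\in X$, record the maps $E\to K$ given by $x\mapsto a*x$ and $x\mapsto x*a$. Also record the maps $K\to E$ given by $w\mapsto a\circ w$ and, in types Ass and Com, by $w\mapsto wa$. There are $q^{O(t^2n+n)}$ records.

In type Lie, (2) and the Jacobi identity give
$$x\circ(a*a')=-a\circ(a'*x)-a'\circ(x*a).$$
By (i), the record determines $\circ:E\times K\to E$. Next,
$$a\circ(x*y)=-x\circ(y*a)-y\circ(a*x).$$
By (ii), the record determines every $x*y$ modulo $Z$.

In types Ass and Com, the identities $x(aa')=(xa)a'$ and $(aa')x=a(a'x)$ determine the products $E\times K\to E$ and $K\times E\to E$. Then $(xy)a=x(ya)$ and $a(xy)=(ax)y$ determine every $xy$ modulo $Z$.

Thus the difference of two multiplications with the same record takes values in $Z$ and vanishes when an argument lies in $I$. ∎

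## 6. Orbits of bilinear maps

Estimates of the following kind are known; see [BLQR] and, for alternating maps, [SX]. We give a short proof covering all three types. Call a bilinear map *spanning* if its values span the target.

**Lemma 6.** *Let $n/5\le r,z\le n$. The number of orbits of $\mathrm{GL}_r(F)\times\mathrm{GL}_z(F)$ on $\mathrm{Bil}(F^r,F^z)$ is $(1+O(q^{-cn^2}))\,\omega(r,z)$. The same holds for the orbits of spanning maps.*

*Proof.* A pair $(g,g')$ fixes $f$ when $f(gx,gy)=g'f(x,y)$ for all $x,y$. The $q-1$ scalar pairs $(a,a^2)$ act trivially, and contribute $\omega(r,z)$ to Burnside's formula.

Multiply any other pair by a scalar pair so that $\rho=\mathrm{rank}(g-1)$ equals $\min_{a\in F}\mathrm{rank}(g-a)$. Put $\rho'=\mathrm{rank}(g'-1)$, so that $\rho+\rho'\ge1$.

By Lemma 2 there is a subspace $R$ of dimension $m=\lceil\rho/3\rceil$ with $R\cap gR=0$. Write $F^r=R\oplus gR\oplus gY$. Among the maps $f$ that vanish whenever an argument lies in $R$, the restriction to $gR\times gY$ is arbitrary. So the fixed-point equations with $x\in R$ and $y\in Y$ have rank $m(r-2m)z\ge c\rho n^2$.

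The equations with $x,y\in\ker(g-1)$ have rank $b(r-\rho)\rho'$. This is at least $c\rho'n^2$ if $\rho\le r/2$. If $\rho>r/2$, then $\rho'\le10\rho$. In both cases the fixed space has codimension at least $c(\rho+\rho')n^2$.

At most $q^{2n(\rho+\rho')}$ normalised pairs have given $\rho,\rho'$. Summing proves the first assertion. The second follows because the proportion of non-spanning maps is at most $q^{z-b(r)}$. ∎

## 7. Almost every algebra is standard

Let $n/2\le r\le3n/4$. An algebra is *standard of rank $r$* if there are a subspace $Z$ of codimension $r$, a complement $V$, a weight $\lambda$ vanishing on $Z$, and $f\in\mathrm{Bil}(V,Z)$ such that
$$xy=f(x,y)+\lambda(x)y-\lambda(y)x,\qquad xw=-wx=2\lambda(x)w,\qquad ww'=0\tag{3}$$
for all $x,y\in V$ and $w,w'\in Z$.

Given such $Z$ and $\lambda$, condition (3) says that $E*E\subseteq Z$ and $E\circ Z=0$, together with $ZE=0$ in types Ass and Com. So it does not depend on $V$. Every choice of $\lambda$ and $f$ gives an algebra: use (2) in type Lie, and $E^3=0$ otherwise.

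In the unital setting, *standard* means of the form $F1\oplus N$, with $N$ a standard ideal of dimension $n-1$.

Put $H(n)=\max_r\,(b(r)+r)(n-r)$, and let $M(n)$ be given by the formula in Theorem A. By (1), both are $\gamma n^3+O(n^2)$, and the maxima occur at $r=(2/3+o(1))n$. Keeping the optimal $r$ for $n-t$ and increasing $z$ by $t$ gives
$$H(n-t)\le H(n)-ctn^2,\qquad M(n-t)\le M(n)-ctn^2\qquad(1\le t\le n/10).\tag{4}$$
Note also that $\omega(r,z)$ lies within absolute constant factors of $q^{1+b(r)z-r^2-z^2}$.

Call a set of algebras on $E$ *negligible* if it has at most $q^{H(n)-cn^2}$ elements and meets at most $q^{M(n)-cn^2}$ isomorphism classes. Any set of size at most $q^{(\gamma-c)n^3}$ is negligible.

**Lemma 7.** *There is an absolute $\varepsilon_0>0$ such that the non-standard algebras admitting a weight of defect at most $\varepsilon_0n$ form a negligible set.*

*Proof.* Fix $r=\dim E/I$, $z=\dim Z$ and $t\le\varepsilon_0n$. There are $O(n^2)$ such triples. There are $q^{rz+O(tn+1)}$ flags $Z\subseteq I$. By Lemma 5, the number of algebras is at most
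$$q^{(b(r)+r)z+O(t^2n+n)}.\tag{5}$$
If $r\notin[n/2,3n/4]$ and $\varepsilon_0$ is small, this is at most $q^{(\gamma-c)n^3}$ by (1). So assume $n/2\le r\le3n/4$. Taking $\varepsilon_0\le1/20$, we have $z\ge n/5$.

Suppose $t=0$. For $x\notin Z$ and $w\in Z$, the element $x*w=\lambda(x)w+\lambda(w)x$ lies in $I=Z$. So $\lambda(Z)=0$ and the algebra is standard.

Suppose $t\ge1$. The exponent in (5) is at most $H(n-t)+O(t^2n)$. By (4), this is at most $H(n)-cn^2$ when $\varepsilon_0$ is small.

To count isomorphism classes, fix a decomposition $E=V\oplus K\oplus Z$ with $I=K\oplus Z$. Let $f\in\mathrm{Bil}(V,Z)$ be the corresponding component of the multiplication. Acting by $\mathrm{GL}(V)\times\mathrm{GL}(Z)$, we may take $f$ from a fixed set of orbit representatives. The multiplication is determined by $f$ and by its group in Lemma 5. By Lemma 6, there are at most $q^{M(n-t)+O(t^2n)}$ classes. Apply (4) again. ∎

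**Theorem 8.** *The non-standard algebras on $E$ form a negligible set. In the unital setting, there are at most $q^{H(n-1)-cn^2}$ non-standard algebras, in at most $q^{M(n-1)-cn^2}$ isomorphism classes.*

*Proof.* Fix a small absolute $\varepsilon\le\varepsilon_0/2$. By Propositions 1 and 4, after discarding $q^{(\gamma-c)n^3}$ algebras we have $\lambda,W,J$ as in Proposition 4.

Suppose the type is Lie, or $\lambda=0$. Then $\lambda$ is a weight, $I\subseteq J$ and $W\cap I\subseteq Z$. So the defect is at most $\dim J/W\le\varepsilon n$, and Lemma 7 applies.

Now suppose the type is Ass or Com and $\lambda\ne0$. From $(xy)w=x(yw)$ with $0\neq w\in W$, we see that $\lambda$ is multiplicative. So $N=\ker\lambda$ is an ideal. We have $N^2\subseteq J$, and $W$ annihilates $N$ on both sides. Thus $N$ has defect at most $\varepsilon n\le\varepsilon_0(n-1)$.

Count the non-standard $N$ by Lemma 7, and the standard ones by (3) and Lemma 6. This gives at most $q^{H(n-1)+O(n)}$ multiplications on a given hyperplane $N$, in at most $q^{M(n-1)+O(n)}$ classes.

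It remains to count codimension-one extensions of $N$, that is, flag data in the language of [AM]. Since $E$ is finite, any element with $\lambda=1$ has an idempotent power $e$, and $\lambda(e)=1$. The operator $1-L_e$ is idempotent, maps $N$ into $J$, and kills $W$. Hence
$$(1-L_e)N=(1-L_e)^2N\subseteq(1-L_e)J$$
has dimension at most $\varepsilon n$. The same holds for $1-R_e$. So the restrictions of $L_e$ and $R_e$ to $N$ have at most $q^{4\varepsilon n^2}$ possibilities.

These restrictions, the vector $e$ and the algebra $N$ determine the multiplication on $E$. We obtain at most $q^{H(n-1)+4\varepsilon n^2+O(n)}$ algebras, in at most $q^{M(n-1)+4\varepsilon n^2+O(n)}$ classes. By (4), this is negligible for small $\varepsilon$.

Finally, if $E$ is unital, then $1w=w$ gives $\lambda(1)=1$. So $E=F1\oplus N$ with $N$ as above. There are at most $q^{2n}$ choices of the vector $1$ and the hyperplane $N$. Lemma 7 in dimension $n-1$ gives the unital statement. ∎

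## 8. Proofs of the main results

### Proof of Theorem B

By Theorem 8, it suffices to count standard algebras. If $\lambda=0$, the isomorphism class is determined by the orbit of $f$. If moreover $f$ is spanning, then $Z=E^2$, so the class determines $r$ and the orbit. By Lemma 6, these algebras give
$$\bigl(1+O(q^{-cn^2})\bigr)\sum_{n/2\le r\le3n/4}\omega(r,n-r)$$
classes. By (1), the remaining terms of the sum in Theorem B are absorbed by the error.

In type Lie with $\lambda\neq0$, choose $x_0$ with $\lambda(x_0)=1$. It acts as $2$ on $Z$ and as $1$ on $(\ker\lambda)/Z$. Since $1\ne2$ in every field,
$$E=Fx_0\ltimes(V_0\oplus Z),\tag{6}$$
where $V_0$ is the $1$-eigenspace in $\ker\lambda$. The class of $E$ is determined by an orbit in $\mathrm{Bil}(V_0,Z)$. So there are at most $q^{M(n-1)+O(n)}$ such classes, and by (4) they are absorbed by the error.

In the unital cases, $N$ is the radical of $F1\oplus N$. So the standard classes correspond bijectively to the non-unital standard classes in dimension $n-1$. ∎

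### The standard loci

Work over $\mathbb Z$, and let $Z$ vary in the Grassmannian of subspaces of codimension $r$. Locally choose a complement $V$. Since $r\ge2$, both $f$ and $\lambda$ can be read off from the structure constants in (3). So the products (3) form a subbundle of the trivial bundle with fibre $\mathrm{Bil}(E,E)$. The Grassmannian is proper, so the image $S_{n,r}$ of this subbundle is closed. Its geometric fibres are irreducible.

A general member determines $Z$. In types Ass and Com, $Z=E^2$ when $f$ is spanning. In type Lie, suppose that $\lambda\neq0$ and that $f$ is spanning on $V\cap\ker\lambda$. Then $E^2+Z=\ker\lambda$, and $Z$ is central in $\ker\lambda$. Hence $Z$ is the second derived algebra of $E$.

Therefore, in every characteristic, $S_{n,r}$ has dimension
$$D(n,r)=(b(r)+r)(n-r)+\begin{cases}0&\text{(Ass, Com)},\\ r&\text{(Lie)},\end{cases}$$
and different $r$ give different loci. In types Ass, Com, Lie respectively, $D(n,r)-D(n,r-1)$ equals
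$$r(2n-3r+1),\qquad \tfrac12(r+1)(2n-3r)+1,\qquad \tfrac12r(2n-3r+1)+1 .$$
So the maximum of $D(n,r)$ is the number $D(n)$ of Theorem A, attained exactly at the stated values of $r$. Clearly $D(n)\ge H(n)$.

### Proof of Theorem A

Let $Y$ be a constructible subset of a scheme of finite type over $\mathbb Z$. By the Lang–Weil estimate [LW], a nonempty fibre $Y_{\mathbb F_p}$ has on the order of $q^{\dim Y_{\mathbb F_p}}$ points over $\mathbb F_q$, where $q=p^j\to\infty$ with $j$ sufficiently divisible. Also $\dim Y_{\mathbb Q}=\dim Y_{\mathbb F_p}$ for all but finitely many $p$.

Consequently, a bound $|Y(\mathbb F_q)|\le Cq^a$ for all $q$ gives $\dim Y_k\le a$ in every characteristic. If also $|Y(\mathbb F_q)|\ge C^{-1}q^a$ for all $q$, then $\dim Y_k=a$.

*Parts 1 and 2.* Let $Y$ be the complement of $\bigcup_rS_{n,r}$. By Theorem 8, $\dim Y_k\le H(n)-cn^2$. So every component of larger dimension is one of the $S_{n,r}$. The computation of $D(n,r)$, together with (6), gives both parts.

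*Part 3.* A standard unital algebra is specified uniquely by a hyperplane $N$, a vector $1\notin N$, and a standard product on $N$. Those of rank $r$ thus form an irreducible constructible set of dimension $(n-1)+n+D(n-1,r)$. By Theorem 8, the complement of these sets has dimension at most $H(n-1)-cn^2$.

*Part 4.* Let $Y=\{(g,\mu): g\in\mathrm{GL}_n,\ g\mu=\mu\}$. Its fibres over $X_{(j)}$ have dimension $n^2-j$. So the number of parameters is $\dim Y_k-n^2$. By Burnside's formula, $|Y(\mathbb F_q)|$ is $|\mathrm{GL}_n(\mathbb F_q)|$ times the number of isomorphism classes. By Theorem B, this equals $q^{n^2+M(n)}$ up to factors bounded independently of $q$. Hence $\dim Y_k-n^2=M(n)$. The unital cases are identical, with $M(n-1)$. ∎

### Proof of the Corollary

Consider the $\mathrm{GL}_n$-torsor over $\mathrm{Hilb}_n(\mathbb A^d)$ parametrising bases of the coordinate ring. By [P, §4], it is the open subscheme of $\mathrm{Com}^1_n\times\mathbb A^{nd}$ consisting of algebras with a generating $d$-tuple.

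So the components of the Hilbert scheme correspond to the components of $\mathrm{Com}^1_n$ that contain a $d$-generated algebra, with dimensions shifted by $nd-n^2$. By Theorem A, the general member of the unique largest component is local with Hilbert function $(1,r,n-1-r)$. It is therefore generated by $r\le d$ elements, and the formula follows from part 3. ∎

### Proof of Theorem C

The first assertion was shown in the proof of Theorem B.

For the second, take $r=\lfloor(2n+1)/3\rfloor$ and $z=n-r$, so that $D(n)=H(n)+r$. Count the products (3) with $\lambda\ne0$ and $f$ spanning on $V\cap\ker\lambda$. Each determines $Z$ and $\lambda$. So there are at least
$$\tfrac12\,q^{rz}(q^r-1)\,q^{b(r)z}\ge\tfrac14\,q^{H(n)+r}$$
Lie brackets on $\mathbb F_q^n$.

By Theorem 8, the brackets that are non-standard, or standard with $\lambda=0$, number $O(nq^{H(n)})$. Their proportion is $O(nq^{-r})$, which is at most $q^{-n/2}$ for large $n$. Every other bracket has the form (6), and so is solvable and not nilpotent. ∎
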